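\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}

\title{Rigidity of certain $S$-arithmetic actions\\ on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\bG{{\mathbf G}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\fg{{\mathfrak g}}
\def\SL{{\rm SL}}
\def\ul{\underline}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gr}{gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}

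\begin{document}
\maketitle

\begin{abstract}
We show that every smooth action of $\SL_n(\ZZ[1/p])$ with $n\geq 3$, or of $\SL_2(\ZZ[1/6])$, on a closed manifold virtually extends to the ambient real Lie group. The manifold may have any dimension, and nothing is assumed about the dynamics. The same holds for every isotropic $S$-arithmetic group $\bG(\ZZ[1/k])$ whose $p$-adic ranks add up to at least two. As an application, the group of M\"obius transformations over $\ZZ[1/k]$ has only one smooth action with infinite image in dimension $n$, namely the conformal one on $S^n$, when $n\geq 5$.
\end{abstract}

\section{Introduction}
By Margulis' superrigidity theorem, linear representations of a higher rank arithmetic group come from the ambient algebraic group. Zimmer's program asks how much of this survives for actions on closed manifolds. Two kinds of answer have been studied extensively:
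\begin{enumerate}
\item Local rigidity, where the action is a perturbation of an algebraic one (see \cite{Fi07}).
\item Global rigidity on manifolds whose dimension is small compared with the group ({\it e.g.} \cite{BFH22,BFH20,BRW22,Gh99}).
\end{enumerate}
For $S$-arithmetic groups, results of the second kind were obtained by Witte and Zimmer \cite{WZ01} on the circle, and by Gonen Cohen \cite{GC} for lattices in $p$-adic groups in dimensions below the rank.

A model for the result of this paper comes from solvable groups. For $k\geq 2$, let $\Gamma_{n,k}=\ZZ[1/k]^n\rtimes\ZZ$, where the generator of $\ZZ$ multiplies by $k$. The case $n=1$ is the Baumslag-Solitar group $BS(1,k)$. The dilation $x\mapsto kx$ and the translations by the vectors of a basis $B$ of $\RR^n$ define a conformal action $\rho_B$ of $\Gamma_{n,k}$ on $S^n=\RR^n\cup\{\infty\}$.
\begin{thm}[Burslem and Wilkinson \cite{BW04} for $n=1$, Asaoka \cite{As12} for $n\geq 2$]
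\label{thm:As}
Each smooth action of $\Gamma_{n,k}$ close enough to $\rho_B$ is smoothly conjugate to some $\rho_{B'}$.
\end{thm}
Okada \cite{Ok19} proved a complex hyperbolic analog. Theorem \ref{thm:As} contains an automatic continuity statement: although $\ZZ[1/k]^n$ acts as an abstract group, its perturbed action extends to $\RR^n$. We prove that, for the semisimple groups over $\ZZ[1/k]$ in which such solvable groups lie, this continuity holds for \emph{all} actions on \emph{all} closed manifolds.

We fix some terminology. Manifolds and actions are of class $C^\infty$, and manifolds need not be connected. For an action $\rho$, we write $\rho^\gamma$ for $\rho(\gamma)$. Let $\Gamma$ be a subgroup of a connected Lie group $G_\infty$. An action $\rho$ of $\Gamma$ on $M$ {\it virtually extends} to $G_\infty$ if the universal cover $\tilde G_\infty$ has a smooth action $\bar\rho$ on $M$ with the following property: each $\gamma$ in some finite index subgroup of $\Gamma$ has a lift $\tilde\gamma\in\tilde G_\infty$ with $\rho^\gamma=\bar\rho^{\tilde\gamma}$.

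\begin{Mthm}
Let $\bG$ be a simply connected semisimple group over $\QQ$ which is almost $\QQ$-simple and $\QQ$-isotropic, and let $k$ be a positive integer with
\begin{equation}
\label{eqn:rank}
\sum_{p\mid k}\rank_{\QQ_p}\bG\geq 2 .
\end{equation}
Then, every smooth action of a finite index subgroup of $\bG(\ZZ[1/k])$ on a closed manifold virtually extends to $\bG(\RR)$.
\end{Mthm}

Condition (\ref{eqn:rank}) holds for $\SL_n(\ZZ[1/k])$ whenever $n\geq 3$ and $k\geq 2$. It holds for every $\bG$ once $k$ has two distinct prime factors, so groups without property (T), such as $\SL_2(\ZZ[1/6])$, are included. For these groups, the theorem reduces the classification of smooth actions, up to finite index, to that of actions of a connected Lie group. There is no such reduction for $k=1$, as the action of $\SL_n(\ZZ)$ on the torus shows.

The proof concerns the action of $G=\prod_{p\mid k}\bG(\QQ_p)$ on the suspension, and it has three steps. We first prove that certain measures invariant under a diagonal subgroup are $G$-invariant. This forces the derivatives of $G$ to grow subexponentially over most of the base. We then improve subexponential growth to boundedness. The Lie group is finally obtained as a closure in $\Diff(M)$.

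This outline is that of Brown, Fisher and Hurtado \cite{BFH22}, but the first two steps need other arguments. In \cite{BFH22,BRW22}, extra invariance comes from roots which are not proportional to any Lyapunov exponent, and this is the source of the bound on the dimension. We allow such resonances. The fast mixing of the base produces symmetries of a leafwise measure, which lie in the product of $\QQ_p$ and a real Lie group. Since a Lie group has no small subgroups, some of them are purely $p$-adic. The use of symmetries and of a product structure for leafwise measures goes back to Katok and Spatzier \cite{KS96} and Einsiedler and Katok \cite{EK03}. Our entropy arguments are modeled on \cite{BRW23,Hu93,LY85}. The linearization of stable sets is a variant of non-stationary normal forms (see \cite{KaS17}) combined with the measurable connections of Eskin and Mirzakhani \cite{EM18}.

In the second step, strong property (T) may fail, and the base is not compact. We keep Lafforgue's idea \cite{La08} of moving through the Weyl chamber along coroots. Each move is estimated by comparing a multiplicity with a Hilbert-Schmidt norm, in the manner of Sarnak and Xue \cite{SX91} and Kelmer and Sarnak \cite{KeS09}. This estimate tolerates a small bad set, so no control of derivatives in the cusps is needed.

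Among the integers $k\geq 2$, Condition (\ref{eqn:rank}) excludes only the powers of a prime $p$ at which $\bG$ has rank one. We do not know whether the theorem holds for $\SL_2(\ZZ[1/p])$.

\section{Proof of Main Theorem}

\subsection{The suspension}
Put $G_\infty=\bG(\RR)$, $G=\prod_{p\mid k}\bG(\QQ_p)$ and $\Gamma=\bG(\ZZ[1/k])$. We refer to \cite{Ma91,PR94} for the following facts. The group $G_\infty$ is connected. The group $G$ is perfect, and is a product of non-compact almost simple groups. The group $\Gamma$ is a lattice in $G_\infty\times G$, and is dense in both factors. Let $\mu_Y$ be the invariant probability measure on $Y=(G_\infty\times G)/\Gamma$. For $g\in G$, put $|g|=\sum_p\log\max\|\Ad g_p^{\pm1}\|$. The letters $c$ and $C$ denote positive constants which may change from line to line.

Fix a maximal split torus over each $\QQ_p$, and let $A\subset G$ be generated by the values at $p$ of its cocharacters. Then, $A$ is free abelian of rank at least two, and $G=\Omega A\Omega$ for a compact set $\Omega$. We regard a root $\beta$ as a linear form on $A$: an element $a$ multiplies the root space $\fg_\beta$ by a power of $p$ whose $p$-adic absolute value is $e^{\beta(a)}$. In particular, $A\cap\ker\beta$ has corank one and centralizes $\fg_\beta$. {\it A root line} is the exponential of a $\QQ_p$-line in a root space. The root lines of the simple roots and their negatives generate $G$.

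In each $p$-adic Lie algebra, take a small lattice which is the sum of its intersections with the weight spaces of $A$. Exponentiating $p^m$ times these lattices, we obtain compact open subgroups $K_m$ $(m\geq 0)$ of $G$. They are normal in $K=K_0$, and they have Iwahori factorizations with respect to the parabolic subgroups containing $A$.

By property $(\tau)$ and the resulting decay of matrix coefficients (\cite{Cl03}, see also \cite{GMO08}), all $K_m$-invariant $\psi,\psi'\in L^2(Y)$ and all $g\in G$ satisfy
\begin{equation}
\label{eqn:mix}
\left|\int(\psi\circ g)\psi'\,d\mu_Y-\int\psi\, d\mu_Y\int\psi'\,d\mu_Y\right|
\leq Ce^{Cm-c|g|}\|\psi\|_2\|\psi'\|_2 .
\end{equation}

Take a Borel fundamental domain $F\subset G_\infty$ for $\Gamma\cap K$ inside a finite union of Siegel sets. Since $K\Gamma=G$, we can identify $Y$ with $F\times K$. Define $\sigma(g,y)\in\Gamma$ by $gy\in(F\times K)\sigma(g,y)$ for $g\in G_\infty\times G$. Then, $\sigma(g,y)=1$ for $g\in K$. By the Siegel property \cite[\S15]{Bo69}, $\sigma(g,y)$ takes only finitely many values when $y\in Y$ and $g$ ranges over a compact subset of $G$.

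Let $\rho$ be an action of $\Gamma$ on a closed Riemannian manifold $M$ of dimension $d\geq1$. {\it The suspension} is the action of $G_\infty\times G$ on $X=Y\times M$ given by
\[
g(y,z)=(gy,\rho^{\sigma(g,y)}(z)).
\]
We write points of $X$ as $x=(y,\ul x)$, $x'=(y',\ul{x'})$. The function
\[
\ell(g,y)=\log\max_{z\in M}\|D_z\rho^{\sigma(g,y)}\|
\]
is a subadditive cocycle. It is bounded for $g$ in a compact subset of $G$, and $\ell(g,\cdot)$ is invariant under some $K_m$.

\subsection{Subexponential growth}
The following proposition is the main step. Its proof is long, and is given in Subsection \ref{sec:invariance}.
\begin{prop}
\label{prop:invariance}
Let $U$ and $U'$ be commuting root lines whose roots are not proportional. If a probability measure $\mu$ on $X$ projects to $\mu_Y$ and is invariant under $A$ and $U'$, then it is invariant under $U$.
\end{prop}

\begin{cor}
\label{cor:invariance}
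If $\mu$ projects to $\mu_Y$ and is invariant under $A$ and one root line, then it is $G$-invariant.
\end{cor}
\begin{proof}
Consider the plane spanned by the given root and another one, and order the rays through the roots in this plane cyclically. Root spaces on adjacent rays commute. Applying the proposition around the circle, we obtain invariance under all root lines of the plane. By (\ref{eqn:rank}), each root lies in such a plane.
\end{proof}

\begin{thm}
\label{thm:growth}
For any $\epsilon,L>0$, there exists $C$ such that
\[
\mu_Y\{y\mid \ell(g,y)>\epsilon n\}\leq C/n
\]
for all $n\geq 1$ and all $g\in G$ with $|g|\leq Ln$.
\end{thm}
\begin{proof}
We first show that $n^{-1}\int\ell(a^n,y)\,d\mu_Y\to0$ for each $a\in A$. Consider the suspension of the action on the sphere bundle $SM$, with the cocycle
\[
\kappa(g,(y,v))=\log\bigl(\|D\rho^{\sigma(g,y)}v\|/\|v\|\bigr).
\]
The measures on $Y\times SM$ which project to $\mu_Y$ form a compact convex set, the test functions being bounded, measurable in $y$ and continuous in $v$. Suppose that the claim fails for $a$. Choose over each $y$ a vector most expanded by $a^n$, average along the orbit segments of length $n$, and pass to a limit. This gives an $a$-invariant measure in this set for which $\kappa(a,\cdot)$ has positive mean.

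Elements commuting with $a$ do not change this mean, so we may assume that the measure is $A$-invariant. The mean of $\kappa(b,\cdot)$ is then a non-zero linear form in $b\in A$. As there are two non-proportional roots, it is non-zero at some $b$ in the kernel of a root. Let $U'$ be a root line of this root. The solvable group $AU'$ commutes with $b$. By amenability, there is an $AU'$-invariant measure over $\mu_Y$ for which $\kappa(b,\cdot)$ has non-zero mean. It is $G$-invariant by Corollary \ref{cor:invariance} for the manifold $SM$. The mean of $\kappa(g,\cdot)$ is now a non-trivial homomorphism from the perfect group $G$ to $\RR$, which is absurd.

Fix a basis of $A$ and $\epsilon'>0$. Take $R$ such that $\int\ell(b^{\pm R},y)\,d\mu_Y\leq\epsilon'R$ for each $b$ in the basis. If $|g|\leq Ln$, then $\ell(g,\cdot)$ is bounded by a constant plus one translated Birkhoff sum of $\ell(b^{\pm R},\cdot)$ for each $b$, of length at most $CLn/R$. These sums have mean at most $CL\epsilon'n$, and variance $O(n)$ by (\ref{eqn:mix}). For small $\epsilon'$, Chebyshev's inequality completes the proof.
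\end{proof}

\subsection{From subexponential to bounded}
The group $G_\infty\times G$ acts isometrically on the Banach space $L^2(Y;C(M))$ by $\pi(g)f=f\circ g^{-1}$. In this subsection, $\|\cdot\|$ is the norm of this space, and $e_m$ is the average of $\pi$ over $K_m$.

\begin{prop}
\label{prop:fixed}
For any $\theta\in C^1(M)$, there exists a $G$-invariant element $\Phi$ of $L^2(Y;C(M))$ with the following property: if $\theta$ is constant on a closed $\Gamma$-invariant set $M'$, then $\Phi$ is equal to the same constant on $Y\times M'$.
\end{prop}

Let $\chi$ be the normalized indicator function of $F_0\times K$, where $F_0\subset F$ is relatively compact and has positive measure. Put $f(y,z)=\chi(y)\theta(z)$. Fix a compactly supported continuous probability density $\varphi$ on $G_\infty$. The operator $\pi(\varphi)$ commutes with $G$. Both $f$ and $\pi(\varphi)f$ are bounded, $K$-invariant and uniformly Lipschitz on the fibers. Moreover, there is a $K$-invariant integrable function $\delta\geq0$ on $Y$ such that
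\begin{equation}
\label{eqn:Sobolev}
|\pi(\varphi)\psi(y)|\leq e^{Cm+\delta(y)}\|\psi\|_2
\end{equation}
for $K_m$-invariant $\psi\in L^2(Y)$. Indeed, this is the Cauchy-Schwarz inequality. The multiplicity of the orbit map on the support of $\varphi$ is at most exponential in the distance from a base point of $G_\infty/(\Gamma\cap K)$, and this distance is integrable by reduction theory.

For a simple root $\alpha$, let $G_\alpha$ be the Levi subgroup whose roots are the multiples of $\alpha$, and let $N_\alpha^\pm$ be the associated unipotent radicals. We say that $a\in A$ is {\it $(L,n)$-regular} if $|a|\leq Ln$ and $\alpha(a)\leq-n/L$ for all simple roots $\alpha$.

\begin{lemma}
\label{lemma:move}
For given $L$ and $m_0$, there exist $c,C>0$ such that
\[
\|e_{m_0}\pi(g)(\pi(u)-1)\pi(a)\pi(\varphi)f\|\leq Cn^{-1/2}
\]
whenever $a$ is $(L,n)$-regular, $\alpha$ is simple, $u\in\exp\fg_{\pm\alpha}$, $g\in G_\alpha$, and $|u|,|g|\leq cn$.
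\end{lemma}
\begin{proof}
Take $w\in A$ on which $\alpha$ vanishes and the other simple roots are negative. It centralizes $G_\alpha$ and contracts $N^+_\alpha$. Put $j=\lfloor c_1n\rfloor$ and $m=\lceil cn\rceil$, where $c\ll c_1\ll 1/L$. We may assume that $n$ is large. Choose $t\in A$ with $|t|\leq Cm$ such that $u'=tut^{-1}\in K_m$, and put $f'=\pi(tw^{-2j}a)f$. The vector to be estimated is
\[
e_{m_0}\pi(gt^{-1}w^j)\,(\pi(u')-1)\,\pi(\varphi)\pi(w^j)f' .
\]
For some $m'\leq Cm$, the element $gt^{-1}w^j$ conjugates $K_{m'}\cap G_\alpha N_\alpha^+$ into $K_{m_0}$. We can therefore insert the average $e'$ over this group before $\pi(u')-1$, with which it commutes. Since $f'$ is invariant under $K\cap N^-_\alpha$, the Iwahori factorization gives
\[
e'\pi(w^j)f'=e'\pi(w^j)e'f'=e_{m'}\pi(w^j)e_{m'}f'.
\]
Hence, it is enough to estimate $(\pi(u')-1)\Theta f'$, where $\Theta=\pi(\varphi)e_{m'}\pi(w^j)e_{m'}$.

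We replace $M$ by a finite set. Let $E\subset M$ be $e^{-2\epsilon n}$-dense, with $\#E\leq Ce^{2d\epsilon n}$. Let $R$ be the restriction of functions to $E$, and let $J$ be the interpolation from $E$ to $M$ by a partition of unity at this scale. Both $f'$ and $\Theta f'$ are averages of translates of $f$ or $\pi(\varphi)f$ by elements of $G$ of size $O(n)$. By Theorem \ref{thm:growth}, applying $JR$ on the fibers changes them by $O(n^{-1/2})$. The complement of $Y'=\{\delta\leq m\}$ has measure $O(1/n)$. Therefore,
\[
\Theta f'=J\Theta'Rf'+O(n^{-1/2}),\qquad\text{where }\Theta'=1_{Y'}R\Theta J .
\]

We regard $\Theta'$ as an operator on the complex Hilbert space $L^2(Y\times E)$. For $\psi\in L^2(Y)$ and $y\in Y'$, Inequalities (\ref{eqn:mix}) and (\ref{eqn:Sobolev}) give $|\Theta\psi(y)|\leq2\|\psi\|_2$, because $m\ll j$. As $\Theta$ and $J$ are positive, we have $|\Theta'\psi(y,z)|\leq 2\|\psi\|_2$ for $\psi\in L^2(Y\times E)$. So the Hilbert-Schmidt norm of $\Theta'$ is at most $2(\#E)^{1/2}$.

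The operator $\Theta'$ commutes with the compact group $K\cap G_\alpha$. Take an irreducible representation of this group in which $u'$ acts non-trivially. The root line of $u'$ meets $K$ in a copy of $\ZZ_p$, and the representation contains a character of $\ZZ_p$ which is non-trivial on $p^m\ZZ_p$. This character has at least $c'p^m$ conjugates under $K\cap\alpha^\vee(\ZZ_p^\times)$, for a fixed $c'>0$. Hence, the representation has dimension at least $c'p^m$. On the sum of these isotypic components, each singular value of $\Theta'$ has at least this multiplicity. Consequently,
\[
\|(\pi(u')-1)J\Theta'Rf'\|\leq C(\#E)^{1/2}p^{-m/2}\|Rf'\|_2\leq Ce^{2d\epsilon n}p^{-m/2}.
\]
This is exponentially small when $\epsilon$ is small compared with $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fixed}]
By a computation in $\SL_2$, the element $\alpha^\vee(p^i)$ is a product of six elements of $\exp\fg_{\pm\alpha}$ of size $O(1+|i|)$. Fix a product $a$ of powers of the elements $\alpha^\vee(p)$ on which all simple roots are negative. For a fixed $L$, we can go from $a^n$ to $a^{2n}$ through $(L,n)$-regular elements by a bounded number of multiplications by $\alpha^\vee(p^i)$, with $|i|/n$ as small as we wish. Lemma \ref{lemma:move} and a telescoping sum give
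\[
\|e_m(\pi(a^{2n})-\pi(a^n))\pi(\varphi)f\|=O(n^{-1/2})
\]
for each $m$. Put $f_i=\pi(a^{2^i})\pi(\varphi)f$. Then, $\Phi_m=\lim_ie_mf_i$ exists.

The elements $g\in G$ such that $e_m\pi(g)f_i\to\Phi_m$ for all $m$ form a group, since $e_m\pi(g)=e_m\pi(g)e_{m'}$ for large $m'$. By Lemma \ref{lemma:move}, this group contains each $\exp\fg_{\pm\alpha}$, so it is $G$. Averaging over $g\in K$, we see that $\Phi=\Phi_m$ does not depend on $m$. For any $g$ and for $m'\gg m\gg 0$,
\[
\pi(g)\Phi=e_m\pi(g)\Phi_{m'}=\lim_ie_m\pi(g)f_i=\Phi .
\]
On $Y\times M'$, the function $f$ is a multiple of $\chi$, so the last assertion follows from (\ref{eqn:mix}).
\end{proof}

\subsection{From the lattice to the Lie group}
\begin{prop}
\label{prop:compact}
If a subset of $\Gamma$ is bounded in $G_\infty$, then its image under $\rho$ is relatively compact in $\Diff(M)$.
\end{prop}
\begin{proof}
The group $\Gamma$ acts on the closed manifold $\hat M=P(TM\oplus\RR)$, a fiberwise compactification of $TM$. Apply Proposition \ref{prop:fixed} to a function on $\hat M$ which is $1$ on the zero section and $0$ at infinity. Since $\Phi$ is $G$-invariant, it lifts to a $\Gamma$-equivariant measurable map from $G_\infty$ to $C(\hat M)$. The sets $\{\Phi>1/2\}$ form a measurable family of bounded neighborhoods $O(h)$ of the zero section of $TM$, with
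\[
O(h\gamma^{-1})=D\rho^\gamma(O(h))
\]
for all $\gamma\in\Gamma$ and almost all $h\in G_\infty$. For $h$ in a set $E$ of positive measure, $O(h)$ lies between the disk bundles of radii $1/C$ and $C$. If $\gamma$ is close enough to the identity in $G_\infty$, then $E\cap E\gamma$ has positive measure, and hence, $\|D\rho^\gamma\|\leq C^2$. Since $\Gamma$ is dense, $\rho$ is $C^1$-bounded on each bounded subset.

This conclusion holds for every action. Applying it to $\hat M$, to the compactified tangent bundle of $\hat M$, and so on, we obtain bounds on all derivatives of $\rho^{\gamma}$ and of its inverse.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By inducing the action to a finite union of copies of the manifold, we may assume that all of $\Gamma$ acts. Let $\bar\Gamma$ be the closure of the graph of $\rho$ in $G_\infty\times\Diff(M)$. By Proposition \ref{prop:compact}, the projection $\bar\Gamma\to G_\infty$ is proper, and hence, surjective. Its kernel $Z$ is a compact group of diffeomorphisms. So $Z$ and $\bar\Gamma$ are Lie groups, and $\bar\Gamma$ acts smoothly on $M$ (see \cite[Chapter V]{MZ55}).

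The Lie algebra of $\bar\Gamma$ is the direct sum of that of $Z$ and a unique complementary ideal. This ideal integrates to a homomorphism $s:\tilde G_\infty\to\bar\Gamma$ over $G_\infty$, whose image commutes with $Z$. On the preimage $\tilde\Gamma$ of $\Gamma$ in $\tilde G_\infty$, the formula
\[
\varepsilon(\tilde\gamma)=(\gamma,\rho^\gamma)\,s(\tilde\gamma)^{-1}
\]
therefore defines a homomorphism to $Z$.

Since $\bG$ is isotropic, $\Gamma$ contains a Baumslag-Solitar group: there are $a\in\Gamma$ and a unipotent $b\in\Gamma\setminus\{1\}$ with $aba^{-1}=b^q$ for some $q\geq2$. The relation lifts to $\tilde\Gamma$ if $\tilde b$ is taken on the one-parameter subgroup of $b$. An element of a compact Lie group which is conjugate to its $q$-th power has finite order. So the image of $\ker\varepsilon$ in $\Gamma$ contains a non-trivial power of $b$. By Margulis' normal subgroup theorem \cite{Ma91}, it has finite index. The action of $\tilde G_\infty$ through $s$ is the required extension.
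\end{proof}

\subsection{Proof of Proposition \ref{prop:invariance}}
\label{sec:invariance}
Let $\beta$ and $\beta'$ be the roots of $U$ and $U'$. We replace $A$ by a subgroup of rank two on which they are independent, and $\mu$ by an ergodic component. Almost every component projects to $\mu_Y$ by (\ref{eqn:mix}), and is $U'$-invariant by Mautner's lemma. Put $N=U\times U'$, $U_0=U\cap K$ and $N_0=U_0\times(U'\cap K)$.

A measurable function $C(x)\geq1$ is {\it tempered} if $\log C(bx)=o(|b|)$ for $b\in A$ and almost every $x$. This is the case if a positive power of it is integrable. Below, $C(x)$ denotes a tempered function which may change from line to line. We use the Oseledets theorem for $\ZZ^2$ (see \cite{BRW23,Hu93}). It splits a bounded linear cocycle into invariant subbundles indexed by linear forms $\chi$ on $A$, {\it the weights}. The projections are tempered, and for each $\epsilon>0$, the norm and conorm of $b\in A$ on the subbundle of weight $\chi$ lie between $C(x)^{-1}e^{\chi(b)-\epsilon|b|}$ and $C(x)e^{\chi(b)+\epsilon|b|}$. Any invariant measurable subbundle splits accordingly.

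\paragraph{Linearization of stable sets.}
Take an open cone in $A\otimes\RR$ on which $\beta,\beta'<0$, and on which $|\chi(a)|\geq 2c|a|$ for all non-zero weights $\chi$ of $TM$. For $a$ in this cone, put $\lambda=c|a|$, and let $e^\Lambda$, with $\Lambda=C|a|$, bound the Lipschitz constants of $a^{\pm1}$ on the fibers. Fix an integer $r\geq 2$ with $r\lambda>8\Lambda$. Let $\cD_x$ be the space of distributions of order less than $2r$ supported at $\ul x$, with the norm dual to $C^{2r}(M)$. These spaces form a bounded linear cocycle. We now fix $a$ in the cone at which distinct weights of $\cD$ take distinct values. Let $T$ denote its action on $\cD$. Write $\cD=\cD^+\oplus\cD^-$, where $\cD^+$ carries the weights with $\chi(a)\geq-\Lambda$.

For $x,x'\in X$, put $d_j=\dist(\ul{a^jx},\ul{a^jx'})$. If $y'\in N_0y$, then $\sigma(a^j,y')=\sigma(a^j,y)$ for all $j\geq0$. For each $\epsilon>0$, there is a tempered function such that, if also $d_i\leq 1/C(a^ix)$ for $0\leq i\leq j$, then
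\begin{equation}
\label{eqn:cone}
d_i\leq C(x)e^{-\lambda i}+C(a^jx)e^{\epsilon(j-i)}d_j\qquad(0\leq i\leq j).
\end{equation}
This is the usual estimate in Lyapunov charts. The displacement contracts by $e^{-\lambda}$ until it enters the center-unstable cone. It then stays in the cone, where it shrinks by at most $e^{-\epsilon}$ per step.

We work in an invariant conull Borel set of Oseledets regular points. {\it The leaf} $\cL(x)$ consists of the points $x'$ of this set such that $y'\in Ny$ and $d_j$ decays exponentially. By (\ref{eqn:cone}), we then have $d_j=O(e^{-\lambda j})$. The group $A$ permutes the leaves.

For a finite formal combination $s=\sum c_i[x_i]$ of points of a leaf $\cL$, let $s_j$ be the corresponding combination of Dirac measures at the points $\ul{a^jx_i}$. Put $e(s)=\limsup j^{-1}\log\|s_j\|$. Let $V(\cL)$ be the space of such combinations modulo those with $e(s)<-\Lambda$. It is filtered by $e$, and $A$ acts on these spaces by filtered isomorphisms. By the choice of $\Lambda$,
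\begin{equation}
\label{eqn:inj}
y'=uy\text{ with }u\in N\text{ and }[x']=[x]\text{ in }V(\cL)\quad\Longrightarrow\quad x'=ux .
\end{equation}
Indeed, $x'$ and $ux$ then lie in one fiber, and their orbits approach faster than $e^{-\Lambda j}$.

Fix $x\in\cL$. Taylor expansion at $\ul{a^jx}$ gives $t_j\in\cD_{a^jx}$ of order less than $r$ with $\|s_j-t_j\|=O(e^{-r\lambda j})$. Hence, $\|t_{j+1}-Tt_j\|=O(e^{-r\lambda j})$, and
\[
\iota_x(s)=\lim_{j\to\infty}T^{-j}t_j^+
\]
exists. It is the unique vector of $\cD^+_x$ for which $s_j-T^j\iota_x(s)$ has exponent less than $-\Lambda$. So $\iota_x$ is an $A$-equivariant embedding of $V(\cL)$ into $\cD_x^+$, which takes $e$ to the Lyapunov exponent of $a$. Its image is spanned by an analytic set, so it depends measurably on $x$. After discarding a null set, the Oseledets splitting of the image gives an isomorphism $\phi_x$ from $V(\cL)$ to the associated graded space $\gr V(\cL)$. Measurable orthonormal bases of the Oseledets spaces give a basis of $\gr V(\cL)$, which we call {\it the frame at $x$}.

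If $y'\in N_0y$ and $d_j\leq De^{-\lambda j/2}$ for all $j\geq0$, where $D\geq 1$, then
\begin{equation}
\label{eqn:transition}
\|\iota_{x'}\iota_x^{-1}\|\leq D^rC(x)C(x').
\end{equation}
To see this, put $v=\iota_x(s)$. The distribution $T^jv$ has order less than $r$ and norm at most $C(x)e^{\Lambda j}\|v\|$. Its Taylor expansion of order less than $2r$ at $\ul{a^jx'}$ has error $O(d_j^r\|T^jv\|)$. We can use these expansions in place of $t_j$ to compute $\iota_{x'}(s)$, and summing the errors gives (\ref{eqn:transition}).

Let $W$ be the unipotent group of automorphisms of $\gr V(\cL)$ which differ from the identity by terms lowering $e$. Put $\cG=N\times W$, and
\[
c(x',x)=(u,\phi_{x'}\phi_x^{-1})\in\cG\qquad\text{for }x,x'\in\cL\text{ with }y'=uy.
\]
This is a cocycle. The vector $\phi_x[x]$ is the class of $[x]$ in degree zero, and is the same for all $x\in\cL$. So (\ref{eqn:inj}) shows that
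\begin{equation}
\label{eqn:pure}
c(x',x)=(u,1)\quad\Longrightarrow\quad x'=ux .
\end{equation}
In particular, $x\mapsto(y,\phi_x)$ embeds $\cL$ into a principal homogeneous space of $\cG$. The frame at $x$ identifies $\cG$ with a fixed group, and {\it balls at $x$} are measured in this frame.

The Lie algebra of $W$ is graded by differences of weights of $\cD$, and $U,U'$ have the weights $\beta,\beta'$. All these forms are negative at $a$, so the rays through them are linearly ordered. Each interval $I$ of rays defines a subgroup $\cG_I=N_I\times W_I$. Let $\cL_I$ be the partition of the leaves by $\cG_I$-orbits. We say that $b\in A$ {\it contracts $I$} if all weights in $I$ are negative at $b$. The ray of $\beta$ gives a group $\cG_\beta=U\times W_\beta$.

\begin{lemma}
\label{lemma:xi}
There is a measurable partition $\xi\geq a^{-1}\xi$, with $N_0$-invariant atoms whose regular points lie in one leaf, such that for almost every $x$:
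\begin{enumerate}
\item $\xi(x)$ contains each $x'\in\cL(x)$ with $c(x',x)=(u,w)$, $u\in N_0$ and $\|w-1\|\leq1/C(x)$;
\item a measurably chosen point $o$ of the atom $\xi(x)$, its center, satisfies $\|(\iota_o\iota_x^{-1})^{\pm1}\|\leq C(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Embed $M$ in a Euclidean space. A generic translate of the dyadic cubes gives increasing finite partitions $\cP_j$ of $M$, of diameter at most $e^{-\lambda j/2}$, such that
\[
\sup_{j\geq0}e^{-3\lambda j/4}/\dist(\ul{a^jx},\partial\cP_j)
\]
has an integrable square root. This function is therefore tempered. Let $\xi$ be the join of the partitions $a^{-j}\cP_j$ and the partition by the $N_0$-orbit of $y$. For the center, choose a point of the atom at which the tempered function in (\ref{eqn:transition}) is at most twice its essential infimum on the atom. This gives (2).

For (1), put $s=[x']-[x]$ and $v=\iota_x(s)$. Since $\phi_x[x']=w^{-1}\phi_x[x]$, we have $\|v\|\leq C(x)\|w-1\|$ for $w$ near $1$. Let $0<\eta<1$, suppose that $d_j>\eta e^{-3\lambda j/4}$ for some $j$, and take the last such $j$. Then, $d_j\leq e^\Lambda\eta e^{-3\lambda j/4}$. The first order part of $t_j$ has size comparable to $d_j$ and lies in $\cD^+$, and the rest is $O(d_j^2)$. Summing the Taylor errors after time $j$ gives $\|t_j^+-T^jv\|\leq C(a^jx)d_j^r$. As $e(s)\leq-\lambda$, we obtain
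\[
d_j\leq C(x)e^{-3\lambda j/4}\|v\|+C(a^jx)d_j^2 .
\]
This is impossible if $\eta$ and $\|v\|/\eta$ are smaller than the inverse of a suitable tempered function. So $d_j\leq\eta e^{-3\lambda j/4}$ for all $j$, and (1) follows.
\end{proof}

\paragraph{Product structure.}
By the lemma, the atoms of $a^{-j}\xi$ at $x$ exhaust the bounded parts of $\cL(x)$. Hence, the conditional measures for the partitions $a^{-j}\xi\vee\cL_I$ combine to a Radon measure on the $\cG_I$-orbit of $x$, defined up to a scalar. Via $c(\cdot,x)$, we regard it as a measure $\nu_x^I$ on $\cG_I$. As usual, uniqueness of conditional measures shows the following on a conull set: these measures are $A$-equivariant, their supports contain the identity, and $\nu^I_{x'}\propto\nu_x^I\,c(x',x)^{-1}$ if $c(x',x)\in\cG_I$.

If $I$ is the disjoint union of intervals $I_1$ and $I_2$, then a $\cG_I$-orbit is the product of its space of $\cG_{I_1}$-orbits and its space of $\cG_{I_2}$-orbits. We call a product set {\it a rectangle}.

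\begin{lemma}
\label{lemma:zeta}
Suppose that $b$ contracts $I=I_1\sqcup I_2$. There is a measurable partition $\zeta$ refining $b^{-1}\zeta$, $\xi$ and $\cL_I$, whose atoms in each $\cG_I$-orbit are cut out by pairwise disjoint rectangles. The rectangle at $x$ contains the ball of radius $1/C(x)$ in the orbit, and lies in the ball of radius $C(x)$.
\end{lemma}
\begin{proof}
Take polynomial maps $P_1,P_2$ on $W$ whose fibers are the cosets $W_{I_1}w$ and $W_{I_2}w$. Then, $P=(P_1,P_2)$ is an embedding with polynomial inverse. Use the center of $\xi(bx)$ as the origin, with its frame, and pull $P$ back by $b$. By Lemma \ref{lemma:xi} (2), this coordinate has tempered distortion near $x$. {\it A cell} of level $j\geq0$ is the product of $N_0y$ with the preimage of a translated dyadic cube of side $2^{-j}$. It meets each $\cG_I$-orbit in a rectangle. By Fubini's theorem, we can choose the translation so that $x$ is at distance at least $4^{-j}/C(x)$ from the boundary of its cell of level $j$, for all $j$.

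Let $j(x)=O(\log C(x))$ be the first level at which the cell of $x$ lies in the set described in Lemma \ref{lemma:xi} (1). Given $\xi(bx)$ and $N_0y$, call a cell of level $j$ admissible if the points $x'$ in it with $j(x')\leq j$ have positive conditional measure. Let $Q(x)$ be the largest admissible cell containing $x$. It contains a ball of radius $1/C(x)$, and meets the leaf inside $\xi(x)$. If $\xi(bx)=\xi(bx')$, then $Q(x)$ and $Q(x')$ are equal or disjoint.

Define the rectangle at $x$ as the intersection of its $\cG_I$-orbit with all $b^{-j}Q(b^jx)$, $j\geq0$. It has the required size since $b$ contracts $I$. For $x,x'$ in one orbit, we have $\xi(b^jx)=\xi(b^jx')$ and $Q(b^jx)=Q(b^jx')$ for large $j$. Descending induction on $j$ shows that their rectangles are equal or disjoint.
\end{proof}

\begin{lemma}
\label{lemma:entropy}
There are linear forms $h_I$ on $A$ such that $H(b\zeta\mid\zeta)=h_I(b)$ for $b$ and $\zeta$ as above. They satisfy $h_I=h_{I_1}+h_{I_2}$.
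\end{lemma}
\begin{proof}
Normalize $\nu^I_x$ so that $\xi(x)$ has mass one, and define an additive cocycle $\omega$ by $b_*\nu^I_x=e^{\omega(b,x)}\nu^I_{bx}$. For $b$ contracting $I$, the function $\omega(b,\cdot)$ is measurably cohomologous to the information function of $\zeta$ given $b^{-1}\zeta$. So $\omega(b^n,\cdot)/n$ converges in probability to the Birkhoff limit of the latter. By the cocycle identity, this limit is $A$-invariant, and hence, equal to $H(b\zeta\mid\zeta)$. It is finite, because the atom of $b^n\zeta$ at $x$ contains a ball of radius $e^{-Cn}$, and such balls have mass at least $e^{-C'n}$ at typical points. The cocycle identity also shows that the limit is additive in $b$. This defines $h_I$. For a subinterval $J$, the same argument gives $h_J(b)=H(b\zeta\mid\zeta\vee\cL_J)$.

Let $\theta$ span an end ray of $I$, and let $J=I\setminus\theta$. Then, $\cG_J$ is normal in $\cG_I$. We claim that
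\begin{equation}
\label{eqn:wall}
0\leq h_I(b)-h_J(b)\leq C|\theta(b)|
\end{equation}
for all $b$ contracting $I$. Divide each atom of $\zeta$ according to the coordinate in the space of $\cG_J$-orbits, with precision $e^{-L|\theta(b)|n}$. Call this partition $\cP$. Then, $H(\cP\mid\zeta)\leq CL|\theta(b)|n+O(1)$, and
\[
nh_I(b)\leq H(\cP\mid\zeta)+\sum_{i<n}H(b\zeta\mid\zeta\vee b^{-i}\cP).
\]
The weights of $\cG_I/\cG_J$ are multiples of $\theta$. So for a large $L$ independent of $b$, the partition $\zeta\vee b^{-i}\cP$ determines the $\cG_J$-orbit up to an error which tends to zero in probability, uniformly in $i<n$. Each term of the sum is thus at most $h_J(b)+o(1)$. This proves (\ref{eqn:wall}).

The cone of elements contracting $I$ has a boundary ray in $\ker\theta$. Hence, $h_I-h_{I\setminus\theta}$ is a multiple of $\theta$. If $\theta'$ spans the other end ray, then
\[
h_I-h_{I\setminus\theta}-h_{I\setminus\theta'}+h_{I\setminus\{\theta,\theta'\}}
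\]
is a multiple of both $\theta$ and $\theta'$, so it vanishes. By induction, $h_I$ is the sum of the forms of the rays in $I$.
\end{proof}

Let $I_-$ and $I_+$ be the sets of rays before and after that of $\beta$. Each $g\in\cG$ can be written uniquely as $g=g_+\tau(g)g_-$, with $g_\pm\in\cG_{I_\pm}$ and $\tau(g)\in\cG_\beta$. The elements $g$ and $\tau(g)$ have the same component in $U$.

\begin{lemma}
\label{lemma:product}
For $x,x'$ in a conull set and in the same leaf, $\nu^\beta_{x'}\propto\nu^\beta_x\,\tau(c(x',x))^{-1}$.
\end{lemma}
\begin{proof}
We first show that $\nu^I_x$ is a product measure for each decomposition $I=I_1\sqcup I_2$. We use the equality case of an information inequality of Kaced, Romashchenko and Vereshchagin \cite{KRV18}. Let $q$ be the conditional measure on an atom of $\zeta$. Let $s_1,s_2$ be the two coordinates, and $q_1,q_2$ their laws. The atoms of $b^n\zeta$ give a family $\cQ$ of disjoint rectangles. Let $q'$ be the measure whose density with respect to $q_1\times q_2$ is $q(Q\mid s_1)q(Q\mid s_2)/q(Q)$ on each $Q\in\cQ$, and zero elsewhere. Then, $q'(Q)=q(Q)$, and the relative entropy of $q'$ with respect to $q_1\times q_2$ is
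\[
H_q(\cQ)-H_q(\cQ\mid s_1)-H_q(\cQ\mid s_2).
\]
The mean of this non-negative quantity over the atoms is zero by Lemma \ref{lemma:entropy}. Hence, $q(Q)=(q_1\times q_2)(Q)$. The rectangles shrink to points as $n\to\infty$, so $q=q_1\times q_2$. Since the rectangles of $b^{-n}\zeta$ exhaust the orbit, $\nu_x^I$ is a product. For almost every $x$, its factors are $\nu_x^{I_1}$ and $\nu_x^{I_2}$.

For $I=\beta\cup I_\pm$, the map $\tau$ is the quotient homomorphism $\cG_I\to\cG_\beta$, and $\nu^\beta_x$ is the factor of $\nu^I_x$ on this quotient. This proves the lemma when $c(x',x)\in\cG_I$.

Next, let $g=c(x',x)$ be typical for the measure on the whole leaf. By the product structure for $I_-$ and $\beta\cup I_+$, the element $g_-$ is typical for $\nu_x^{I_-}$. It therefore represents a point of our conull set. Passing through this point, we obtain the formula for almost every $x'$ in the leaf of $x$. Finally, for a given pair $x,x'$, apply this to $(x'',x)$ and $(x'',x')$ with $x''$ typical, and let $c(x'',x')$ tend to the identity.
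\end{proof}

\paragraph{The leafwise measure does not determine the base point.}
Let $S(x)$ be $\nu_x^\beta$ written in the frame at $x$. It belongs to the separable metrizable space $\cM$ of Radon measures on the fixed group $U\times W_\beta$, up to scalars, whose supports contain the identity. The linear algebraic group $B$ of graded automorphisms of $W_\beta$ acts continuously on $\cM$. We have
\[
S(a^nx)=R_n(x)\Delta^nS(x),
\]
where $\Delta$ acts as $a$ on $U$ and as $e^{\theta(a)}$ on the part of weight $\theta$, and $R_n$ is a bounded cocycle in $B$ with zero exponents. Note that $\Delta$ commutes with $B$.

For $v\in U'$ and almost every $x$, the point $vx$ is in our conull set and lies in $\cL(x)$. A non-trivial $b\in A\cap\ker\beta'$ commutes with $v$, so it maps $c(vx,x)$ to $c(vbx,bx)$. By Poincar\'e recurrence, $c(vx,x)\in\cG_{\beta'}$. Lemma \ref{lemma:product} gives
\begin{equation}
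\label{eqn:U'}
S(vx)=Q(v,x)S(x),
\end{equation}
where $Q(v,x)\in B$ is the change of frame. Put $U'_j=a^{-j}(U'\cap K)a^j$. Since
\[
Q(v,x)=R_j(vx)^{-1}Q(a^jva^{-j},a^jx)R_j(x),
\]
we have $\log\|Q(v,x)^{\pm1}\|=o(j)$ in probability when $v$ is uniformly distributed in $U'_j$.

Let $\eta_i$ be the partition of $Y$ into the orbits of $U_i=a^iU_0a^{-i}$. Put $h=H(\eta_1\mid\eta_0)=|\beta(a)|$.

\begin{lemma}
\label{lemma:factor}
After replacing $a$ by a power, there are an invertible extension $(\hat X,\hat\mu,a)$ of $(X,\mu,a)$, a measurable map $g$ from $\hat X$ to a compact subset of $B$, and an $a$-invariant $\sigma$-algebra $\cZ$, such that $\hat S=gS$ is $\cZ$-measurable and $H(\eta_1\mid\eta_0\vee\cZ)>0$.
\end{lemma}
\begin{proof}
Fix a compact symmetric neighborhood $\Omega$ of the identity in $B$. Take $\Sigma\subset B$ with $\Omega\Sigma=B$, having at most $Ce^{Ct}$ elements $s$ with $\|s^{\pm1}\|\leq e^t$. Along a forward orbit, we can successively choose $g_i\in\Omega$ and $s_i\in\Sigma$ with $g_{i+1}R_1(a^ix)=s_ig_i$. Only finitely many elements of $\Sigma$ occur. A Ces\`aro limit gives an invariant measure $\hat\mu$ over $\mu$ on the space $\hat X$ of two-sided sequences of this kind. Put $g=g_0$, and let $\cZ$ be generated by all translates of $\hat S$ and $s_0$. Then,
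\begin{equation}
\label{eqn:evolution}
\hat S\circ a^i=s_{i-1}\cdots s_0\Delta^i\hat S,\qquad s_{i-1}\cdots s_0=g_iR_ig_0^{-1}.
\end{equation}
If we use $a^t$ in place of $a$, then $H(s_0)=o(t)$, because $R_n$ is bounded with zero exponents. We may therefore assume that $H(s_0)<h$.

Let $\cA$ be a finite partition of $Y$ into sets invariant under some $K_m$. We claim that
\begin{equation}
\label{eqn:rate}
h(a,\cA)-h(a,\cA\mid\cZ)\leq H(s_0).
\end{equation}
Let $\cP$ record $s_0$ and the position of $\hat S$ in a finite partition of $\cM$ with null boundaries. Write $\cA^n$ and $\cP^n$ for the names along $n$ steps. It is enough to bound their mutual information by $nH(s_0)+o(n)$. Take $v$ uniformly in $U'_{Ln}$ and independent of the point of $\hat X$. Then,
\[
I(\cA^n;\cP^n)\leq I(\cA^n;vx)+H(\cP^n\mid vx).
\]
Given $vx$, the point $x$ is uniformly distributed on a $U'_{Ln}$-orbit, since $\mu$ is $U'$-invariant. The partition $\cA^n$ has at most $e^{Cn}$ atoms, and they are $K_{Cn}$-invariant. So (\ref{eqn:mix}) shows that the first term tends to zero if $L$ is fixed large enough.

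For the second term, (\ref{eqn:U'}) gives $\hat S=qS(vx)$, where $q\in B$ satisfies $\|q^{\pm1}\|\leq e^{\epsilon n}$ with probability tending to one. On this event, specifying $q$ up to a relative error $e^{-3\epsilon n}$ costs entropy at most $C\epsilon n+C$. Specifying $s_0,\dots,s_{n-1}$ costs at most $nH(s_0)$. By (\ref{eqn:evolution}), these data and $vx$ determine each $\hat S\circ a^i$, $i<n$, up to an element of $B$ which tends to the identity in probability, uniformly in $i$. Each letter of $\cP^n$ is thus predicted with error probability $o(1)$. Fano's inequality gives $H(\cP^n\mid vx)\leq nH(s_0)+C\epsilon n+o(n)$, and (\ref{eqn:rate}) follows.

Let $\cQ$ be the partition of $Y=F\times K$ by cosets of $U_1K_m$, with $m$ so large that $\eta_1=\eta_0\vee\cQ$. Let $\cQ'$ run through finite partitions increasing to $\eta_0$, each invariant under an open subgroup of $K$. Put $\cA=\cQ\vee\cQ'$. Its past $\bigvee_{i\geq1}a^{-i}\cA$ is coarser than $\eta_0$. Given this past and $\cQ'$, the entropy of $\cQ$ is therefore at least $h$. By (\ref{eqn:rate}), conditioning further on $\cZ$ lowers it by at most $H(s_0)$. Hence, $H(\cQ\mid\cQ'\vee\cZ)\geq h-H(s_0)$, and we pass to the limit in $\cQ'$.
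\end{proof}

Replacing $a$ by a power changes neither the leaves nor the measures on them, and (\ref{eqn:cone}) holds for the power with $\lambda$ and $\Lambda$ multiplied accordingly. Put $h_0=H(\eta_1\mid\eta_0\vee\cZ)$. We now find many pairs of points in one leaf with the same value of $\hat S$.

\begin{lemma}
\label{lemma:pairs}
For any $\delta>0$, there exist $X'\subset X$ with $\mu(X')>1-\delta$, a constant $D$ and an integer $m\geq0$ with the following property. For each $n\geq1$, there is a coupling $(\hat x,\hat x')$ of $\hat\mu$ with itself such that
\begin{enumerate}
\item $\hat S(\hat x')=\hat S(\hat x)$, and $y'=uy$ with $u\in U_m$;
\item $H(u\bmod U_{m+n}\mid\hat x)\geq nh_0/2$;
\item $d_i\leq De^{-\lambda i}$ for all $i\geq0$ if $x\in X'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use (\ref{eqn:cone}) with $\epsilon=h_0/20d$. Choose $X'$ and $D$ so that its tempered function satisfies $C(a^ix)\leq De^i$ for $x\in X'$ and $i\geq0$. Following Ma\~n\'e \cite{Mn81}, let $\cA$ be the partition which records, for $x\in X'$, the return time $t$ to $X'$ and the position $\ul x$ up to $e^{-(\Lambda+1)t}/D$. The complement of $X'$ is one atom. Since $t$ is integrable, $H(\cA)<\infty$. Put
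\[
\cF_m=\eta_m\vee\cZ\vee\bigvee_{i\geq0}a^{-i}\cA .
\]
Then, $a\cF_m\geq\cF_m$. If $x\in X'$, any point in the same atom of $\cF_m$ satisfies $d_i\leq1/C(a^ix)$ for all $i\geq 0$.

Let $\cY$ be the $\sigma$-algebra of $Y$. By the chain rule and martingale convergence,
\begin{align*}
H(\eta_{m+1}\mid\cF_m)+H(a\cA\mid\cF_{m+1})
&=\lim_{n\to\infty}\frac1nH(\eta_{m+n}\vee a\cA\vee\dots\vee a^n\cA\mid\eta_m\vee\cZ)\\
&\geq h_0+H(a\cA\mid\cF_0\vee\cY).
\end{align*}
As $m\to\infty$, the second term on the left tends to the last term on the right. So we can fix $m$ such that $H(\eta_{m+n}\mid\cF_m)\geq3nh_0/4$ for all $n$.

For a large integer $J$, let $\cP$ be a partition of $M$ of diameter $e^{-4\epsilon J}$, with $H(\cP)\leq4d\epsilon J+C$. We have
\[
I(\eta_{m+n};a^{-j}\cP\mid\cF_m)\leq H(\cP\mid a^j\cF_m)-H(\cP\mid a^{j+n}\cF_m),
\]
and the sum of the right side over $j\geq 0$ is at most $nH(\cP)$. Hence, some $j\in[J,2J]$ satisfies $H(\eta_{m+n}\mid\cF_m\vee a^{-j}\cP)\geq nh_0/2$. Take $\hat x$ and $\hat x'$ conditionally independent over $\cF_m\vee a^{-j}\cP$. Then, (1) and (2) hold. By (\ref{eqn:cone}),
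\[
d_i\leq De^{-\lambda i}+C(a^jx)e^{-\epsilon j}\qquad(x\in X',\ i\leq j).
\]
Let $J\to\infty$, and take a weak limit of these couplings. Since the marginals are fixed, Lusin's theorem shows that closed conditions on measurable functions of $\hat x$ and of $\hat x'$ pass to the limit. The conditional entropy in (2) is upper semicontinuous. So the limit satisfies (1), (2) and (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:invariance}]
The real Lie group $B'=B\ltimes W_\beta$ acts on $W_\beta$ by automorphisms and right translations. Let $\Sigma_x\subset U\times B'$ be the stabilizer of $S(x)$ up to scalars. It is a closed subgroup. The set of $x$ for which $\Sigma_x\cap U$ is trivial is $A$-invariant. Suppose that it is conull.

Then, $\Sigma_x\cap(U_0\times B')$ embeds properly into $B'$, so it is a Lie group. Its projection to the profinite group $U_0$ is therefore locally constant. It follows that, for each compact $\Omega'\subset B'$, the projection of $\Sigma_x\cap(U_0\times\Omega')$ to $U_0$ is finite.

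Apply Lemma \ref{lemma:pairs} with $\delta=h_0/10h$. Shrinking $X'$ slightly, we may assume that the tempered functions in (\ref{eqn:transition}) and the norms of the Oseledets projections are bounded on $X'$. If $x,x'\in X'$, then they lie in one leaf by (3). By (\ref{eqn:transition}), both $c(x',x)$ and the change of frame stay in compact sets independent of $n$. Lemma \ref{lemma:product} and (1) now show that $\Sigma_x$ meets $\{u\}\times\Omega'$, for a fixed compact set $\Omega'$. So $u$ lies in a finite set which depends only on $x$. Its cardinality is bounded by a constant outside a set of measure $\delta$. By (2),
\[
nh_0/2\leq C+3\delta nh=C+3nh_0/10
\]
for all $n$, which is absurd.

Hence, $\Sigma_x\cap U$ is a non-trivial closed subgroup of $U\cong\QQ_p$ for almost every $x$. It is equivariant under $a$, which contracts $U$. By Poincar\'e recurrence, it is all of $U$. Since $U$ is a union of compact groups, the scalars are equal to one, and $\nu^\beta_x$ is $U$-invariant. By (\ref{eqn:pure}), this translation on the leaf is the given action of $U$ on $X$. So the conditional measures of $\mu$ for $\xi\vee\cL_\beta$ are $U_0$-invariant. Therefore, $\mu$ is invariant under $U_0$ and its conjugates by $A$, whose union is $U$.
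\end{proof}

\section{Classification of the actions of the M\"obius groups}
We return to the sphere. Identify the group of orientation preserving conformal transformations of $S^n$ with the identity component of the orthogonal group of
\[
2x_0x_{n+1}+x_1^2+\dots+x_n^2 .
\]
Let $\Lambda_{n,k}$ be its subgroup of matrices with entries in $\ZZ[1/k]$. It contains the dilation by $k$ and the translations by $2\ZZ^n$. Hence, its conformal action restricts to one of the actions $\rho_B$ of $\Gamma_{n,k}$. For the larger group, Theorem \ref{thm:As} has the following global form, in which the parameter $B'$ also disappears.

\begin{thm}
Let $n,k\geq2$. Suppose that $n\geq5$, or that $k$ has two distinct prime factors. Then, every smooth action of $\Lambda_{n,k}$ with infinite image on a closed connected $n$-manifold $M$ is smoothly conjugate to the conformal action on $S^n$.
\end{thm}
\begin{proof}
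Let $\bG$ be the spin group of the above form. It is almost $\QQ$-simple and isotropic, and the image of $\bG(\ZZ[1/k])$ is commensurable with $\Lambda_{n,k}$. A non-degenerate form in at least seven variables over $\QQ_p$ has Witt index at least two, so (\ref{eqn:rank}) holds in both cases. By Main Theorem, the given action $\rho$ virtually extends to an action of the simply connected group with Lie algebra $\mathfrak{so}(n+1,1)$. This action is non-trivial since $\rho$ has infinite image.

A proper subalgebra of $\mathfrak{so}(n+1,1)$ has codimension at least $n$, with equality only if it is parabolic. So a non-trivial orbit is open and covers $S^n$ equivariantly. Since $S^n$ is simply connected, the orbit is $S^n$. Being compact and open, it is all of $M$.

We may thus assume that $M=S^n$, and that $\rho^\gamma=\gamma$ for $\gamma$ in a normal subgroup $\Lambda'$ of finite index. For any $\gamma\in\Lambda_{n,k}$, the diffeomorphism $\gamma^{-1}\rho^\gamma$ commutes with $\Lambda'$, which is dense in the conformal group. Each point of $S^n$ is the only fixed point of its stabilizer in this group. Therefore, $\rho^\gamma=\gamma$.
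\end{proof}

\end{document}
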